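# Global regularity of the Navier–Stokes equations under fast inhomogeneous rotation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the three-dimensional Navier–Stokes equations with a Coriolis force $\Omega B(x)\times u$, where $B$ is any smooth divergence-free field with bounded derivatives and with $|B|$ bounded above and below. Both its length and its direction may depend on all three variables. We prove that every datum in $H^{1/2}$ gives a global smooth solution when $|\Omega|$ is large, in the whole space and in every periodic or partially periodic domain. This extends the global regularity theorems of Babin–Mahalov–Nicolaenko and Chemin–Desjardins–Gallagher–Grenier from constant to inhomogeneous rotation.

## 1. Introduction

Let $X=\mathbb R^3/\Gamma$, where $\Gamma$ is a discrete subgroup of $\mathbb R^3$, possibly trivial. We study

$$
\partial_tu+u\cdot\nabla u-\Delta u+\Omega\,B(x)\times u+\nabla\pi=0,\qquad \operatorname{div}u=0,\qquad u(0)=u_0. \tag{1.1}
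$$

Any positive viscosity reduces to this case by rescaling $t$, $u$ and $\Omega$.

For fixed $\Omega$ and smooth bounded $B$ with bounded derivatives, the Coriolis term is bounded on every $H^s$, so the Fujita–Kato theory applies (see [2]). A divergence-free $u_0\in H^{1/2}$ gives a unique maximal solution in $C([0,T^*);H^{1/2})\cap L^2_{\rm loc}([0,T^*);H^{3/2})$. It is smooth for $t>0$ and keeps any additional Sobolev regularity of $u_0$. If $T^*<\infty$, its $L^2(0,T^*;H^{3/2})$ norm is infinite. The question is whether fast rotation forces $T^*=\infty$.

### Previous results

For **constant** $B$ the answer is yes. This is due to Babin, Mahalov and Nicolaenko [1] on tori, to Chemin, Desjardins, Gallagher and Grenier [4] on $\mathbb R^3$, and to Gallay and Roussier-Michon [8] on $\mathbb R^2\times\mathbb T$. Refinements include [5, 10, 11], and [13] reviews the known thresholds. In this case the Coriolis operator is a Fourier multiplier whose group preserves every Sobolev norm.

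For **variable** $B$ that property fails, and much less is known.

* Gallagher and Saint-Raymond [7] identified the weak limit of Leray solutions for nonvanishing $B=b(x_1,x_2)e_3$, under structural assumptions on $b$. They observed that the Coriolis group need not be uniformly bounded on $H^s$ for $s\ge1/2$. They also singled out fields of variable direction, depending on all three variables, as a more physical problem in which even the kernel of the operator is difficult to determine.
* Majdoub and Paicu [14] proved global existence of strong solutions for *small* data when $B$ is independent of $x_3$. For large data they obtained a *finite* lifespan independent of $\Omega$ when $B$ depends on a *single* space variable.

To my knowledge, global regularity for general large data has not been established for any nonconstant $B$. Even a lifespan independent of $\Omega$ was unavailable for general $B$.

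### The result

Let $\Phi_\sigma$ be the flow of $B$. We assume:

**(H)** $B:X\to\mathbb R^3$ is smooth and bounded with all its derivatives, $\inf|B|>0$, and $\sup_{\sigma\in\mathbb R,\,x\in X}\det d\Phi_\sigma(x)<\infty$.

The last condition is automatic if $\operatorname{div}B=0$. It also holds if $B=fB_0$, where $\operatorname{div}B_0=0$ and $f,1/f$ are bounded.

**Theorem.** *Assume* (H).

**(a)** *For every divergence-free $u_0\in H^{1/2}(X)$ there is $\Omega_0$ such that, for $|\Omega|\ge\Omega_0$, the solution of (1.1) is global and is smooth for $t>0$.*

**(b)** *For every $E>0$ there is $C=C(E,B,X)$ with the following property. If $u_0\in H^6$ is divergence-free, $\|u_0\|_{L^2}\le E$, and*

$$
|\Omega|\ge C\,(1+\|u_0\|_{H^6})^{1/2},
$$

*then the solution is global and*

$$
\sup_{t\ge0}\|\nabla^ku(t)\|_{L^2}\le C|\Omega|^{k/3},\qquad 0\le k\le6 .
$$

No symmetry of $B$, spectral assumption or nonresonance condition is needed. The field lines may be chaotic. Combined with the local theory for $|\Omega|\le\Omega_0$, part (a) also gives a lifespan bounded below uniformly in $\Omega\in\mathbb R$.

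The dependence of $C$ on $E$ is not explicit. Unlike [14], we do not allow zeros of $B$, time dependence of $B$, or vanishing vertical viscosity.

### The method

The starting point is an idea of Dalibard and Saint-Raymond [6], developed for a linear thin-layer $\beta$-plane model. Inhomogeneous rotation creates its own small scale, even from slowly varying data. At that scale the dynamics is semiclassical: energy follows the rays of a Hamiltonian, and viscosity damps it at a rate proportional to $|\xi|^2$.

For (1.1) the scale is $h=|\Omega|^{-1/3}$. We allow the solution to reach this scale and show that the nonlinearity cannot take it further. There are three steps.

1. Semiclassical dispersion gives the *two-dimensional* Ladyzhenskaya inequality after averaging in time. Here we use frequency-dependent time intervals, as in Burq–Gérard–Tzvetkov [3].
2. At frequency $1/h$, only waves with $\xi\parallel B$ or $\xi\perp B$ can interact appreciably. Incompressibility cancels the interactions of the first kind.
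3. Waves with $\xi\perp B$ are dangerous only if they concentrate in thin columns. Since the flow of $B$ essentially preserves transverse area, viscosity removes all but a narrow sector of their frequencies. This prevents the concentration.

## 2. Rescaling and notation

Replacing $B$ by $-B$ if necessary, assume $\Omega\ge1$. Put

$$
h=\Omega^{-1/3},\qquad D=h\nabla,\qquad A=\mathbb P(B\times\mathbb P\,\cdot),
$$

where $\mathbb P$ is the Leray projector. Measuring time in units of $h^2$, equation (1.1) becomes

$$
\partial_tu+h^{-1}Au-h^2\Delta u=-h\,\mathbb P(u\cdot Du). \tag{2.1}
$$

A *linear solution* is a divergence-free solution of (2.1) with the right side replaced by zero. Linear and nonlinear solutions satisfy

$$
\|u(t)\|_{L^2}^2+2\int_0^t\|Du\|_{L^2}^2=\|u(0)\|_{L^2}^2. \tag{2.2}
$$

Constants never depend on $h$. The notation $o(1)$ refers to $h\to0$ with all other parameters fixed. We fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

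### Norms

Define

$$
\|f\|_q=h^{1-2/q}\|f\|_{L^q},\qquad \|f\|_{(s)}=\|(1-h^2\Delta)^{s/2}f\|_{L^2},\qquad \|u\|_{p,q;I}=\big\|\,\|u(t)\|_q\big\|_{L^p(I)}.
$$

With the usual relations between exponents, Hölder's inequality reads

$$
\|hfg\|_q\le\|f\|_{q_1}\|g\|_{q_2},\qquad h\int|f_1f_2f_3|\le\|f_1\|_{q_1}\|f_2\|_{q_2}\|f_3\|_{q_3}.
$$

The operator $B\times$ is skew, and its commutator with $(1-h^2\Delta)^{s/2}$ gains a factor $h$. Hence, for real divergence-free $f$ and $s\ge0$,

$$
|h^{-1}\langle Af,f\rangle_{(s)}|\lesssim\|f\|_{(s)}^2. \tag{2.3}
$$

For a linear solution $v$, combine this with $\|v\|_{(k)}^2\le\varepsilon\|v\|_{(k+1)}^2+C_\varepsilon\|v\|_2^2$. The energy estimate gives

$$
\|v(t)\|_{(k)}^2\le e^{-t}\|v(0)\|_{(k)}^2+C_k\|v(0)\|_2^2. \tag{2.4}
$$

### Symbols

Let $\mathcal S$ be the class of smooth functions on $X\times\mathbb R^3$ that are bounded with all derivatives and supported in some annulus $R^{-1}\le|\xi|\le R$. We use the left quantization $\operatorname{Op}_\hbar(a)=a(x,-i\hbar\nabla)$, and write $\operatorname{Op}=\operatorname{Op}_h$.

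We use the standard expansions for products and adjoints, and the following two facts [15]:

* $\|\operatorname{Op}(a)\|_{L^2\to L^2}\le\sup|a|+o(1)$, also for matrix symbols;
* $\operatorname{Re}\operatorname{Op}(a)\ge-C_ah$ if $a\ge0$ (Gårding's inequality).

If $a(x,\cdot)$ is the Fourier transform of a finite measure, let $[a]$ be the supremum over $x$ of its total variation. Then $\sup|a|\le[a]$, $[ab]\le[a][b]$, and $\|\operatorname{Op}(a)\|_{L^\infty\to L^\infty}\le[a]$. By interpolation, for scalar $a\in\mathcal S$ and $q\ge2$,

$$
\|\operatorname{Op}(a)\|_{L^q\to L^q}\le(\sup|a|)^{2/q}[a]^{1-2/q}+o(1). \tag{2.5}
$$

Writing $\chi(|\cdot|)$ as a Fourier integral shows that, for any family of $3\times3$ matrices $T_x$,

$$
[\chi(|T_x\xi|)]\le C, \tag{2.6}
$$

with an absolute constant.

Finally set

$$
n=\frac B{|B|},\qquad \xi_\parallel=n\cdot\xi,\qquad \xi_\perp=\xi-\xi_\parallel n,\qquad \omega(x,\xi)=\frac{B(x)\cdot\xi}{|\xi|},
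$$

$$
\Sigma_{\rm eq}=\{\xi_\parallel=0\},\qquad \Sigma_{\rm pol}=\{\xi_\perp=0\},\qquad \Sigma=\Sigma_{\rm eq}\cup\Sigma_{\rm pol}.
$$

Let $P(\xi)$ be the projection on $\xi^\perp$, and let $\mathcal J(\xi)=\frac{\xi}{|\xi|}\times$. For any vector $z$,

$$
P(z\times)P=\frac{z\cdot\xi}{|\xi|}\,\mathcal J. \tag{2.7}
$$

Thus $A$ has principal symbol $\omega\mathcal J$. The projections $\Pi_\pm=\frac12(P\pm i\mathcal J)$ do not depend on $x$, and $\mathcal J\Pi_\pm=\mp i\Pi_\pm$.

## 3. Dispersion at the small scale

Fix $R\geq1$. Let $\omega_R\in\mathcal S$ be real and equal to $\omega$ for $(4R)^{-1}\le|\xi|\le4R$. Let $H_h$ be its Weyl quantization, and put $\mathcal U_h(t)=e^{-itH_h/h}$.

Call $a\in\mathcal S$ **$\theta$-narrow** if for each $x$ there is a unit vector $e\perp n(x)$ such that

$$
\operatorname{supp}a(x,\cdot)\subset\{|e\cdot\xi|\le\theta,\ \ |\xi_\parallel|\le|\xi|/2\}.
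$$

No regularity of $e$ in $x$ is required.

**Lemma 1.** *Let $a\in\mathcal S$ be scalar and supported in $R^{-1}\le|\xi|\le R$. Let $k(t)$ be the $L^1\to L^\infty$ norm of $\operatorname{Op}(a)\mathcal U_h(t)\operatorname{Op}(a)^*$. There are $t_0,C>0$ such that, for $0<|t|\le t_0$:*

1. *$k(t)\le Ch^{-2}|t|^{-1}$.*
2. *If $|\xi_\parallel||\xi_\perp|$ is bounded below on $\operatorname{supp}a$, then $k(t)\le Ch^{-3/2}|t|^{-3/2}$.*
3. *If $a$ is $\theta$-narrow with $\theta\le\theta_0$, then $k(t)\le(C\theta[a]^2+o(1))h^{-2}|t|^{-1}$. In this case $t_0,\theta_0,C$ depend only on $R,B,X$.*

*Proof.* First compute the Hessian of $\omega$ in $\xi$; for constant $B$, compare [12]. We have $\omega=|B|\cos\vartheta$, where $\vartheta$ is the angle between $\xi$ and $n$. Off $\Sigma_{\rm pol}$, the Hessian splits into a block on the plane spanned by $n,\xi$ and a scalar in the normal direction. The determinant of the block and the scalar are, respectively,

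$$
-\frac{|B|^2|\xi_\perp|^2}{|\xi|^6}\qquad\text{and}\qquad-\frac{|B|\,\xi_\parallel}{|\xi|^3}. \tag{3.1}
$$

On $\Sigma_{\rm pol}$ the Hessian is nondegenerate on $n^\perp$. Its rank is therefore at least two everywhere, and three off $\Sigma$.

Let $\psi(\xi)$ equal $1$ on the given annulus and be supported in $(2R)^{-1}\le|\xi|\le2R$. For small $|t|$, the WKB construction [15, §10.2] represents $\mathcal U_h(t)\operatorname{Op}(\psi)$, modulo $O(h^\infty)$ on $L^2$, by the kernel

$$
(2\pi h)^{-3}\int e^{i((x-y)\cdot\xi-t\tilde\omega(t,x,\xi))/h}\,b(t,x,\xi;h)\,d\xi, \tag{3.2}
$$

summed over the $\Gamma$-translates of $y$. Here $\tilde\omega|_{t=0}=\omega$, and $b$ is supported in $\xi\in\operatorname{supp}\psi$. All derivatives of $\tilde\omega$ and $b$ are bounded there, uniformly in $x$ and $h$, because those of $\omega_R$ are.

Composition on the right with $\operatorname{Op}(a)^*$ multiplies the amplitude by $\bar a(y,\xi)$. Composition on the left with $\operatorname{Op}(a)$ costs a factor $[a]$. The remainder stays $O(h^\infty)$, since $\operatorname{Op}(a):L^2\to L^\infty$ has norm $O(h^{-3/2})$.

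Fix a small $\rho>0$ and take $t_0\ll\rho$. If $|x-y|\ge\rho$, integration by parts bounds the kernel by $O(h^N\langle x-y\rangle^{-N})$ for every $N$. This is summable over $\Gamma$. If $|x-y|\le\rho$, then $\tilde\omega(t,x,\cdot)-\omega(y,\cdot)=O(\rho)$ in $C^2$.

We use the standard stationary phase bound [9, §7.7]. If $|\det\phi''|$ is bounded below on the compact support of an amplitude $b$ in $\mathbb R^d$, then

$$
\Big|\int e^{i(z\cdot\xi+\mu\phi(\xi))}b(\xi)\,d\xi\Big|\le C|\mu|^{-d/2}.
$$

The bound is uniform in $z$, and over bounded smooth families of $\phi$ and $b$. After a partition of unity, its application on two-dimensional slices proves 1. Its application with $d=3$ proves 2.

For 3, fix $y$ and the corresponding vector $e$. Insert in the amplitude the factor $\chi(|e\cdot\xi|/\theta)$ and a smooth conic cutoff which equals $1$ for $|\xi_\parallel|\le|\xi|/2$ and vanishes for $|\xi_\parallel|\ge3|\xi|/4$. Both equal $1$ on $\operatorname{supp}a(y,\cdot)$.

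Now expand $\bar a(y,\cdot)$ as a Fourier integral. This costs a factor $[a]$ and changes only the linear part of the phase. By (3.1), if $\rho$ and $\theta_0$ are small, the Hessian along each plane $e\cdot\xi=s$ with $|s|\le2\theta$ is uniformly nondegenerate on the remaining support. Each plane contributes $O(h/|t|)$. Integration in $s$ gives the factor $\theta$. ∎

For a divergence-free field $u$ on an interval $I$ with $|I|\le1$, put

$$
F=\partial_tu+h^{-1}Au,\qquad N_I(u)=\sup_I\|u\|_{(3)}+\int_I\|F\|_{(3)}\,dt .
$$

Let $\Delta_K$, $K=1,2,4,\dots$, be an inhomogeneous Littlewood–Paley decomposition, and let $\tilde\Delta_K$ be slightly enlarged blocks. We index the blocks by $\lambda=hK$ and write

$$
u_\lambda=\Delta_Ku,\qquad g_\lambda=\|\tilde\Delta_Ku\|_2+K^{-4}\|u\|_2.
$$

Then

$$
\sum_\lambda\lambda^2g_\lambda^2\lesssim\|Du\|_2^2+h^2\|u\|_2^2. \tag{3.3}
$$

**Lemma 2.** *Let $1/p+1/q=1/2$ with $2<q<\infty$. For every interval $J\subset I$ with $|J|\le\lambda$,*

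$$
\|u_\lambda\|_{p,q;J}\lesssim\lambda^{3/p}\Big(\frac1{|J|}\int_Jg_\lambda+\int_J\|F_\lambda\|_2\Big). \tag{3.4}
$$

*Consequently,*

$$
\|u_\lambda\|_{p,q;I}+\|Du_\lambda\|_{p,q;I}\lesssim\min(\lambda^{2/p},\lambda^{-1/2})\,N_I(u), \tag{3.5}
$$

$$
\|u\|_{p,q;I}+\|Du\|_{p,q;I}\lesssim N_I(u). \tag{3.6}
$$

*Proof.* Let $\varphi\in C_c^\infty(\mathbb R^3\setminus0)$, and let $\tilde\varphi$ be an annular cutoff equal to $1$ near its support. Set $w_\pm=\operatorname{Op}_\hbar(\varphi\Pi_\pm)u$. The symbol $P$ is homogeneous of degree zero. Thus, for $R$ large enough and any $0<\hbar\le1$, the symbolic calculus and (2.7) give

$$
\partial_tw_\pm\mp\frac ihH_\hbar w_\pm=\operatorname{Op}_\hbar(\varphi\Pi_\pm)F+r_\pm,\qquad
\|r_\pm\|_2\lesssim\frac\hbar h\big(\|\operatorname{Op}_\hbar(\tilde\varphi)u\|_2+\hbar^4\|u\|_2\big). \tag{3.7}
$$

For $K>1$, take $\hbar=1/K$ and $\operatorname{Op}_\hbar(\varphi)=\Delta_K$. Then $\|r_\pm\|_2\lesssim g_\lambda/\lambda$, and the propagator of (3.7) is $\mathcal U_\hbar(\mp t/\lambda)$.

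Choose $a(\xi)\in\mathcal S$ equal to $1$ on $\operatorname{supp}\varphi$. Lemma 1(1), the $TT^*$ argument and the Hardy–Littlewood–Sobolev inequality give

$$
\|\operatorname{Op}_\hbar(a)\mathcal U_\hbar(t)f\|_{L^p([-1,1];L^q)}\lesssim\hbar^{-2/p}\|f\|_2.
$$

Rescaling time and passing to our norms turns the constant into $\lambda^{1/p}h^{2/p}\hbar^{-2/p}=\lambda^{3/p}$. Apply Duhamel's formula from a time in $J$ at which $\|u_\lambda\|_2$ is at most its average. This proves (3.4) for $K>1$. For $K=1$, use Bernstein's inequality and $\|\partial_tu_\lambda\|_2\lesssim h^{-1}\|u\|_2+\|F_\lambda\|_2$.

For $\lambda\le1$, divide $I$ into $O(1/\lambda)$ intervals to obtain (3.5). For $\lambda>1$, take $J=I$ and use $\lambda^{1+3/p-3}\le\lambda^{-1/2}$. Summing over $\lambda$ gives (3.6). ∎

In particular, $N_I(u)$ controls $\|u\|_{4,4;I}$ and $\|u\|_{3,3;I}$. The latter bound can be improved microlocally.

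**Lemma 3.** *Uniformly over divergence-free $u$ with $N_I(u)\le M$:*

1. *If $a\in\mathcal S$ vanishes on $\Sigma$, then $\|\operatorname{Op}(a)u\|_{3,3;I}=o(1)$.*
2. *If $a$ is as in Lemma 1(3), then $\|\operatorname{Op}(a)u\|_{3,3;I}\le C_R\,\theta^{1/6}[a]M+o(1)$.*

*Proof.* By interpolation, the $L^{3/2}\to L^3$ norm of $\operatorname{Op}(a)\mathcal U_h(t)\operatorname{Op}(a)^*$ is at most $([a]+o(1))^{4/3}k(t)^{1/3}$. The $TT^*$ argument and Young's inequality in time give

$$
\|\operatorname{Op}(a)\mathcal U_h(t)f\|_{3,3;[0,t_0]}^2\le h^{2/3}([a]+o(1))^{4/3}\,\|k^{1/3}\|_{L^{3/2}(-t_0,t_0)}\,\|f\|_2^2.
$$

The time integral converges for each bound in Lemma 1. Use (3.7) with $\hbar=h$ and $\varphi=1$ on the annulus containing $\operatorname{supp}a$. Duhamel's formula, on $O(1/t_0)$ intervals, transfers this estimate to $u$. Lemma 1(3) then proves 2. Lemma 1(2) gives $\|\operatorname{Op}(a)u\|_{3,3;I}=O(h^{1/12})$ whenever $|\xi_\parallel||\xi_\perp|$ is bounded below on $\operatorname{supp}a$.

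For 1, put

$$
k_\delta=\big(1-\chi(|\xi_\parallel|/\delta)\big)\big(1-\chi(|\xi_\perp|/\delta)\big).
$$

The last estimate applies to $ak_\delta$. Since $a$ vanishes on $\Sigma$, we have $\sup|a(1-k_\delta)|\lesssim\delta$. Also $[a(1-k_\delta)]\lesssim1$ by (2.6). By (2.5) and (3.6), this second piece contributes at most $C\delta^{2/3}M+o(1)$. Let $h\to0$ and then $\delta\to0$. ∎

The next lemma is the averaged Ladyzhenskaya inequality. It plays the role that resonance counting plays in [1].

**Lemma 4.** *Let $|I|=1$, and put*

$$
m=\sup_I\|u\|_{(1)},\qquad f=\int_I\|F\|_{(1)},\qquad d^2=\int_I\big(\|Du\|_2^2+h^2\|u\|_2^2\big).
$$

*Then $\|u\|_{4,4;I}^4\lesssim(m+f)^2d^2+f^4$.*

*Proof.* By (3.3) and (3.4),

$$
\sum_{\lambda>1}\|u_\lambda\|_{4,4;I}\lesssim\sum_{\lambda>1}\lambda^{-1/4}(d+f)\lesssim d+f.
$$

This suffices for the high frequencies, since $d\le m$.

For $\lambda\le1$ let $S_\lambda=(\sum_{\mu\le\lambda}|u_\mu|^2)^{1/2}$. Partition $I$ into intervals $J$ with $\lambda/2\le|J|\le\lambda$. For $\mu\le\lambda$, subdivide $J$ into $O(\lambda/\mu)$ pieces of length at most $\mu$. Then (3.4) gives $\|u_\mu\|_{4,4;J}\lesssim\mu^{1/2}\lambda^{1/4}(m+f)$. Hence

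$$
\|S_\lambda\|_{4,4;J}^2\lesssim\lambda^{3/2}(m+f)^2.
$$

Also, by (3.4) and Cauchy–Schwarz,

$$
\|u_\lambda\|_{4,4;J}^2\lesssim\lambda^{1/2}\int_Jg_\lambda^2+\lambda^{3/2}\Big(\int_J\|F\|_2\Big)^2.
$$

Put $G=\|S_1\|_{4,4;I}$. Since $S_1^4\le2\sum_{\lambda\le1}S_\lambda^2|u_\lambda|^2$,

$$
\begin{aligned}
G^4&\le2\sum_{\lambda\le1}\sum_J\|S_\lambda\|_{4,4;J}^2\|u_\lambda\|_{4,4;J}^2\\
&\lesssim(m+f)^2\sum_\lambda\lambda^2\int_Ig_\lambda^2+G^2f^2\sum_{\lambda\le1}\lambda^{3/2}\\
&\lesssim(m+f)^2d^2+G^2f^2 .
\end{aligned}
$$

Young's inequality and the Littlewood–Paley square function inequality finish the proof. ∎

## 4. A priori estimates

**Lemma 5.** *Let $k\ge6$ be an integer. Suppose $u$ solves (2.1) on $[0,T]$, with $\|u(0)\|_{(k)}\le M$ and $\sup_{[0,T]}\|u\|_{(k-1)}\le M$. Then, for every $I\subset[0,T]$ with $|I|\le1$,*

$$
\sup_{[0,T]}\|u\|_{(k)}+N_I(u)\le C(M,k). \tag{4.1}
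$$

*If $|I|=1$, then also*

$$
\|u\|_{4,4;I}^4\le C(M)\Big(\int_I\|Du\|_2^2+h^2\Big). \tag{4.2}
$$

*The constants do not depend on $T$.*

*Proof.* The Gagliardo–Nirenberg inequality with exponent $j/m$, interpolated with $\|D^jf\|_2\le\|f\|_{(m)}$, gives

$$
\|D^jf\|_r\lesssim\|f\|_q^\alpha\|f\|_{(m)}^{1-\alpha},\qquad 0\le\alpha\le1-\frac jm,\qquad \frac1r=\frac\alpha q+\frac{1-\alpha}2 . \tag{4.3}
$$

The powers of $h$ match because $1-2/r=\alpha(1-2/q)$.

Take $q=2k+2$ and $\beta=1+1/k$. If $i+j\le m-1$ and $m\le k$, we can choose admissible exponents $\alpha$ for $D^if$ and $D^jg$ whose sum is $\beta$. The corresponding values of $1/r$ then sum to $1/2$. Therefore

$$
\big\|h|D^if||D^jg|\big\|_2\lesssim(\|f\|_q+\|g\|_q)^\beta\,(\|f\|_{(m)}+\|g\|_{(m)})^{2-\beta}. \tag{4.4}
$$

*The bound on $N_I$.* Let $Z=\|u\|_q+\|Du\|_q$. Here $F=h^2\Delta u-h\mathbb P(u\cdot Du)$. Apply (4.4) with $f=u$, $g=Du$ and $m=4$, and use (3.6):

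$$
\|Z\|_{L^2(I)}\lesssim N_I(u)\lesssim M+M^{2-\beta}|I|^{1-\beta/2}\|Z\|_{L^2(I)}^\beta .
$$

Since $\beta<2$, continuity in the length of $I$ bounds both quantities on intervals of a length depending only on $M,k$. Subdivision bounds them for all $|I|\le1$.

*The bound on $\|u\|_{(k)}$.* Put $y=\|u\|_{(k)}^2$ and $Y=\|Du\|_{(k)}$. In the energy estimate, the term in which the transporting field is not differentiated vanishes. Apply (4.4) to the other nonlinear terms, with $f=g=Du$ and $m=k$. With (2.3), this gives

$$
\tfrac12y'+Y^2\lesssim y+Z^\beta Y^{2-\beta}y^{1/2}.
$$

By Young's inequality, $y'+Y^2\lesssim(1+Z^2)(1+y)$. Interpolation gives $y^2\le M^2(y+Y^2)$. Hence $z=(1+y)^{-1}$ satisfies

$$
z'\ge c-C(1+Z^2)z,
$$

with $c,C>0$ depending only on $M,k$. Integrating from $\max(0,t-1)$ to $t$ bounds $z(t)$ from below. This proves (4.1).

*The $L^4$ bound.* Take $k=6$, so that $q=14$. Apply (4.3) to $Du$, with $m=2$ and $\alpha=1/6$:

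$$
\|h\,u\cdot Du\|_{(1)}\lesssim Z\big(\|Du\|_{7/3}+\|D^2u\|_{7/3}\big)\lesssim Z^{7/6}\|Du\|_{(2)}^{5/6}.
$$

By (4.1) and interpolation, $\|Du\|_{(2)}\le C(M)\|Du\|_2^{3/5}$. Thus

$$
\|F\|_{(1)}\le C(M)(1+Z^{7/6})\|Du\|_2^{1/2}.
$$

Since $Z^{7/6}$ is bounded in $L^{4/3}(I)$, we obtain $\int_I\|F\|_{(1)}\le C(M)\big(\int_I\|Du\|_2^2\big)^{1/4}$. Lemma 4 now gives (4.2). ∎

## 5. Depletion of the nonlinearity

Fix $M$. Let $v$ be a linear solution on $[0,\infty)$ with $\|v(0)\|_{(5)}\le M$. Let $I\subset[0,\infty)$ be an interval with $|I|\le1$. By (2.4), $N_I(v)\lesssim M$.

Call $(v,I)$ **$(L,\eta)$-admissible** if $h\le\eta$ and

$$
\text{either}\quad I\subset[L,\infty)\qquad\text{or}\qquad\|Dv(0)\|_2\le\eta .
$$

The following lemma is the only place where the condition on $\det d\Phi_\sigma$ is used.

**Lemma 6.** *Let $c\in\mathcal S$ vanish on $\Sigma_{\rm pol}$. For every $\varepsilon>0$ there are $L,\eta>0$ such that $\|\operatorname{Op}(c)v\|_{3,3;I}\le\varepsilon$ for every $(L,\eta)$-admissible pair.*

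*Proof.* Let $c$ be supported in $R^{-1}\le|\xi|\le R$. Put $c_0=c\,\chi(4|\xi_\parallel|/|\xi|)$. The difference $c-c_0$ vanishes on $\Sigma$, so by Lemma 3(1) it suffices to treat $c_0$.

We will choose a small $\theta$ and then a large $S$. Constants denoted by $C$ in this proof are independent of both.

**Step 1. Removing two narrow sectors.** For $\xi\perp B(x)$, put $\xi(\sigma)=d\Phi_\sigma(x)^{-T}\xi$. Since $d\Phi_\sigma(x)B(x)=B(\Phi_\sigma x)$, we have $\xi(\sigma)\perp B(\Phi_\sigma x)$.

If $e_1,e_2$ is an orthonormal basis of $B(x)^\perp$, the cofactor identity and (H) give

$$
|e_1(\sigma)\times e_2(\sigma)|=\frac{|B(\Phi_\sigma x)|}{|B(x)|\det d\Phi_\sigma(x)}\ge\kappa^2,
$$

where $\kappa>0$ is independent of $x,\sigma$. In particular $|e_1(\sigma)|^2+|e_2(\sigma)|^2\ge2\kappa^2$.

Define the nonnegative quadratic forms

$$
Q_x^\pm(\xi)=\frac1S\int_0^S\big|d\Phi_{\pm\sigma}(x)^{-T}\xi_\perp\big|^2\,d\sigma .
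$$

They vanish on $n(x)$ and have trace at least $2\kappa^2$. Hence there are unit vectors $e^\pm\perp n(x)$ such that $Q_x^\pm(\xi)\ge\kappa^2(e^\pm\cdot\xi)^2$.

Put $\chi_\pm=\chi(\sqrt{Q^\pm}/\theta)$ and decompose

$$
c_0=c_0\chi_++c_0(1-\chi_+)\chi_-+a,\qquad a=c_0(1-\chi_+)(1-\chi_-).
$$

All three symbols belong to $\mathcal S$. By (2.6), their norms $[\cdot]$ are bounded independently of $\theta,S$. The first two are $(2\theta/\kappa)$-narrow. By Lemma 3(2), their contribution is at most

$$
C\theta^{1/6}+o(1). \tag{5.1}
$$

**Step 2. A weight adapted to the remaining rays.** Let

$$
\mathcal G=\big\{(x,\xi)\in\Sigma_{\rm eq}:\ (2R)^{-1}\le|\xi|\le R,\ \ Q^+_x(\xi)\ge\theta^2,\ \ Q^-_x(\xi)\ge\theta^2\big\}.
$$

Put $\Lambda=S\theta^3$ and

$$
V=|\xi|^{-2}\big(\partial_\xi\omega\cdot\partial_x-\partial_x\omega\cdot\partial_\xi\big).
$$

We claim that there are $r>0$ and $W\in\mathcal S$ with

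$$
0\le W\le1,\qquad W=1\text{ on }\mathcal G,\qquad |VW|\le\Lambda^{-1},\qquad |\xi|\ge r\text{ on }\operatorname{supp}W. \tag{5.2}
$$

On $\Sigma_{\rm eq}$ we have

$$
V=|\xi|^{-3}\big(B\cdot\partial_x-((dB)^T\xi)\cdot\partial_\xi\big).
$$

Its orbits there are the curves $(\Phi_\sigma x,\xi(\sigma))$, parametrized by $\ell$ with $d\ell=|\xi(\sigma)|^3d\sigma$. For an orbit starting in $\mathcal G$, Jensen's inequality gives

$$
\int_0^S|\xi(\pm\sigma)|^3\,d\sigma\ge S\,Q_x^\pm(\xi)^{3/2}\ge\Lambda .
$$

So these orbits exist for $|\ell|\le\Lambda$, and $|\sigma|\le S$ on that range. They therefore stay in an annulus $2r\le|\xi|\le(2r)^{-1}$, with $r>0$ depending on $S,R,B$.

Multiply $V$ by an annular cutoff equal to $1$ for $r\le|\xi|\le1/r$, and let $\Psi_\ell$ be the resulting complete flow. Its derivatives are bounded for $|\ell|\le\Lambda$. Choose $\zeta\in\mathcal S$ with $0\le\zeta\le1$, equal to $1$ on $\bigcup_{0\le\ell\le\Lambda}\Psi_\ell(\mathcal G)$ and supported within a small distance of this set. Such a function is obtained by mollifying the indicator of a neighbourhood. Set

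$$
W=\frac1\Lambda\int_0^\Lambda\zeta\circ\Psi_\ell\,d\ell .
$$

Then $W=1$ on $\mathcal G$. Its support lies near $\bigcup_{|\ell|\le\Lambda}\Psi_\ell(\mathcal G)$. If the distance above is small enough, it lies in $r<|\xi|<1/r$, where $VW=(\zeta\circ\Psi_\Lambda-\zeta)/\Lambda$. This proves (5.2).

**Step 3. Damping.** The two helical modes have the same frequency on $\Sigma_{\rm eq}$ and may exchange energy there. We therefore estimate their total weighted energy,

$$
m(t)=\operatorname{Re}\langle\operatorname{Op}(W)v(t),v(t)\rangle .
$$

The Coriolis contribution to $m'$ is $\operatorname{Re}\langle h^{-1}[A,\operatorname{Op}(W)]v,v\rangle$. The symbol $W$ is scalar and supported away from $\xi=0$. Thus, modulo $O(h)$ on $L^2$, the operator $h^{-1}[A,\operatorname{Op}(W)]$ has symbol

$$
-i|\xi|^2(VW)\mathcal J-i\omega\sum_j(\partial_{x_j}W)\,\partial_{\xi_j}\mathcal J .
$$

By (2.7), $P(\partial_{\xi_j}\mathcal J)P=0$. Since $v$ is divergence-free, the second term contributes $O(h)\|v\|_2^2$. Up to an error of the same size, the first contributes

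$$
\operatorname{Re}\sum_j\big\langle\operatorname{Op}(-i(VW)\mathcal J)D_jv,D_jv\big\rangle\le(\Lambda^{-1}+o(1))\|Dv\|_2^2 .
$$

The viscous contribution is $-2\operatorname{Re}\langle\operatorname{Op}(|\xi|^2W)v,v\rangle+O(h)\|v\|_2^2$. Gårding's inequality, applied to $(|\xi|^2-r^2)W$, now gives

$$
m'\le-2r^2m+(\Lambda^{-1}+o(1))\|Dv\|_2^2+O(h).
$$

Moreover, $\operatorname{Op}(W)$ annihilates frequencies with $|\xi|<r$. Hence $|m(0)|\le C\min(1,\|Dv(0)\|_2/r)$ for small $h$. Using (2.2), we obtain, uniformly for admissible pairs and $t\in I$,

$$
m(t)\le C\gamma+o(1),\qquad \gamma:=\Lambda^{-1}+e^{-2r^2L}+\eta/r . \tag{5.3}
$$

**Step 4. Conclusion.** Put $a_\delta=a\,\chi(|\xi_\parallel|/\delta)$. The difference $a-a_\delta$ vanishes on $\Sigma$, so it contributes $o(1)$.

If $(x,\xi)\in\operatorname{supp}a_\delta$, then $(x,\xi_\perp)\in\mathcal G$. We may therefore fix $\delta$ so small that $W\ge1/2$ on $\operatorname{supp}a_\delta$. Then $|a_\delta|^2\le CW$. By Gårding's inequality and (5.3),

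$$
\sup_{t\in I}\|\operatorname{Op}(a_\delta)v(t)\|_2^2\le C\gamma+o(1).
$$

On the other hand, $[a_\delta]\le C$ by (2.6). Thus (2.5) and (3.6) give $\|\operatorname{Op}(a_\delta)v\|_{4,4;I}\le C+o(1)$.

Now use $\|f\|_{3,3;I}^3\le\|f\|_{2,2;I}\|f\|_{4,4;I}^2$ and (5.1):

$$
\|\operatorname{Op}(c)v\|_{3,3;I}\le C\big(\theta^{1/6}+\gamma^{1/6}\big)+o(1).
$$

Choose $\theta$ small, then $S$ so that $\Lambda$ is large. This fixes $r$, $W$ and $\delta$. Finally choose $L$ large and $\eta$ small. ∎

Define

$$
\mathcal B(u,v)=h\int_X(u\cdot Dv)\cdot u\,dx .
$$

**Proposition 7.** *For every $M,\varepsilon>0$ there are $L,\eta>0$ such that*

$$
\Big|\int_I\mathcal B(u,v)\,dt\Big|\le\varepsilon
$$

*whenever $(v,I)$ is $(L,\eta)$-admissible and $u$ is divergence-free with $N_I(u)\le M$.*

*Proof.* Put

$$
\psi(\xi)=\chi(|\xi|/R)-\chi(2R|\xi|),\qquad \bar u=\operatorname{Op}(\psi)u,\qquad \bar v=\operatorname{Op}(\psi)v.
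$$

Use (3.5) with $(p,q)=(6,3)$ and Hölder's inequality. For $h\le1/R$, replacing $(u,v)$ by $(\bar u,\bar v)$ changes the integral by $O(M^3R^{-1/3})$. Fix $R$ so that this is less than $\varepsilon/2$.

Call a function *negligible* if its $\|\cdot\|_{3,3;I}$ norm can be made uniformly as small as we wish by taking $L$ large and $\eta$ small. All the factors below are bounded in that norm by $C(M,R)$, by (2.5) and (3.6). So a trilinear term with one negligible factor can be discarded. We write $\approx$ for equality up to such terms. A derivative $D$ falling on a coefficient gains a factor $h$, and such terms are discarded too.

Let $D_\parallel=n\cdot D$ and $D_\perp=D-nD_\parallel$. Split $\bar u=u^{\rm e}+u^{\rm p}$, where

$$
u^{\rm e}=\operatorname{Op}\Big(\psi\frac{|\xi_\perp|^2}{|\xi|^2}\Big)u,\qquad
u^{\rm p}=\operatorname{Op}\Big(\psi\frac{\xi_\parallel^2}{|\xi|^2}\Big)u .
$$

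By Lemma 3(1), the functions

$$
D_\parallel u^{\rm e},\qquad D_\perp u^{\rm p},\qquad n\cdot u^{\rm p}
$$

are negligible. For the last one, use $u=\mathbb Pu$ to write its symbol as $\psi\,\xi_\parallel^2|\xi|^{-2}n^TP(\xi)$. This vanishes on $\Sigma$, because $P(\xi)n=0$ on $\Sigma_{\rm pol}$.

By Lemma 6, $D_\perp\bar v$ and $D_\perp D_\parallel\bar v$ are negligible. Therefore

$$
\int_I\mathcal B(\bar u,\bar v)\,dt\approx h\iint(n\cdot u^{\rm e})\,u^{\rm e}\cdot D_\parallel\bar v+h\iint(n\cdot u^{\rm e})\,u^{\rm p}\cdot D_\parallel\bar v .
$$

In the first integral, integrate $D_\parallel$ by parts. Every resulting term contains $D_\parallel u^{\rm e}$ or an extra factor $h$.

In the second integral, write

$$
u^{\rm e}=\sum_jD_{\perp,j}f_j+O(h),\qquad f_j=\operatorname{Op}\big(-i\psi\,\xi_{\perp,j}|\xi|^{-2}\big)u,
$$

and integrate $D_{\perp,j}$ by parts. Every resulting term contains $D_\perp u^{\rm p}$, $D_\perp D_\parallel\bar v$, or an extra factor $h$. Both integrals can thus be made arbitrarily small. ∎

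## 6. Global regularity for smooth data

**Proposition 8.** *For every $E>0$ there are $\eta,C>0$ such that the following holds. If $h\le\eta$, $\|u(0)\|_2\le E$ and $\|D^6u(0)\|_2\le\eta$, then the solution of (2.1) is global and $\sup_{t\ge0}\|u(t)\|_{(6)}\le C$.*

Since $h^6=\Omega^{-2}$, this is part (b) of the Theorem.

*Proof.* With $C_5$ as in (2.4), define

$$
M_0^2=(C_5+1)E^2+1,\qquad M=M_0+1.
$$

By Lemma 5 and the continuation criterion, it suffices to show that $\|u(t)\|_{(5)}$ never reaches $M$ when $\eta$ is small.

Suppose otherwise. Then there is a sequence $h\to0$ and there are solutions $u=u_h$ with

$$
\|u(0)\|_2\le E,\qquad \|D^6u(0)\|_2\to0,
$$

each having a first time $T_h$ at which $\|u(T_h)\|_{(5)}=M$. By interpolation, $\|Du(0)\|_2\to0$ and $\|u(0)\|_{(6)}^2\le E^2+o(1)$. Lemma 5 applies on $[0,T_h]$ with $k=6$. In particular, Proposition 7 is available there with a fixed bound $C(M)$ in place of $M$.

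We compare $u$ with the linear solution $v$ that agrees with it at a time $s_h$. We will take either $s_h=0$, or $s_h=T_h-L$ with $e^{-L}M^2\le1$. In both cases (2.4) gives, for small $h$,

$$
\|v(T_h)\|_{(5)}\le M_0,\qquad \|v(T_h)\|_{(6)}\le C(M).
$$

Thus $w=u-v$ satisfies $\|w(T_h)\|_{(5)}\ge1$ and $\|w(T_h)\|_{(6)}\le C(M)$. By interpolation, $\frac12\|w(T_h)\|_2^2\ge c_0$, where $c_0>0$ is independent of $h$ and $L$.

On the other hand,

$$
\frac12\frac d{dt}\|w\|_2^2+\|Dw\|_2^2=-h\int(u\cdot Du)\cdot(u-v)=-\mathcal B(u,v).
$$

Hence

$$
c_0\le\Big|\int_{s_h}^{T_h}\mathcal B(u,v)\,dt\Big|. \tag{6.1}
$$

After passing to a subsequence, there are two cases.

*Case 1: $T_h$ is bounded.* Take $s_h=0$. Then $\|Dv(0)\|_2\to0$. Proposition 7, applied on a bounded number of intervals, shows that the right side of (6.1) tends to zero. This is a contradiction.

*Case 2: $T_h\to\infty$.* Let $I_j=[T_h-j-1,T_h-j]$ for $j=0,1,2,\dots$. By a diagonal argument we may assume that

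$$
\int_{I_j}\|Du\|_2^2\longrightarrow d_j\qquad\text{for every }j.
$$

By (2.2), $\sum_jd_j\le E^2/2$.

Take integers $L>L_0$ and put $s_h=T_h-L$. We have $|\mathcal B(u,v)|\le\|u\|_4^2\|Dv\|_2$. By Cauchy–Schwarz, (4.2), and (2.2) for $v$,

$$
\limsup_{h\to0}\int_{T_h-L}^{T_h-L_0}|\mathcal B(u,v)|\,dt\le C(M)\,E\,\Big(\sum_{j\ge L_0}d_j\Big)^{1/2}.
$$

The right side does not depend on $L$. Fix $L_0$ so that it is less than $c_0/3$.

The remaining $L_0$ unit intervals all begin at least $L-L_0$ after the initial time of $v$. By Proposition 7, for $L$ large and $h$ small, each contributes at most $c_0/(3L_0)$. This again contradicts (6.1). ∎

## 7. Data in $H^{1/2}$

We now prove part (a). Fix a divergence-free $u_0\in H^{1/2}$, and let $\tau=h^{1/7}$. By Proposition 8 and (2.2), it suffices to show that for small $h$ the solution of (2.1) exists up to time $\tau$, and that

$$
\|D^6u(\tau)\|_2\longrightarrow0. \tag{7.1}
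$$

Split $u_0=U_0+w_0$, where $U_0=\operatorname{Op}(\chi(|\xi|))u_0$. For every $k$,

$$
\|DU_0\|_{(k)}=O(h^{1/2}),\qquad \|w_0\|_{(1/2)}=o(h^{1/2}).
$$

**The smooth part.** Let $U$ solve (2.1) with datum $U_0$. For small $h$, Proposition 8 shows that $U$ is global. By induction in Lemma 5, every norm $\|U(t)\|_{(k)}$ is bounded uniformly in $t$ and $h$.

By (4.1) and (3.6), $\|U\|_{2,28;[0,1]}\lesssim1$. Applying (4.3) with $q=28$, $r=14$ and $m$ large gives $\|D^jU\|_{2,14;[0,1]}\lesssim1$ for each $j$. In our normalization, the Sobolev inequality reads

$$
\|f\|_\infty\lesssim h^{-1/14}\big(\|f\|_{14}+\|Df\|_{14}\big).
$$

Consequently,

$$
a(t):=1+\sum_{j\le8}\|D^jU(t)\|_\infty\qquad\text{satisfies}\qquad\int_0^\tau a\lesssim\tau^{1/2}h^{-1/14}=1 . \tag{7.2}
$$

The differentiated energy estimate gives

$$
\frac d{dt}\|DU\|_2^2\lesssim a\,\|DU\|_2^2+\|U\|_2\|DU\|_2.
$$

Thus $\|DU(\tau)\|_2\lesssim h^{1/2}+\tau$. Interpolating with the bound on $\|U\|_{(7)}$, we obtain $\|D^6U(\tau)\|_2\to0$.

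**The remainder.** The difference $w=u-U$ solves

$$
\partial_tw+h^{-1}Aw-h^2\Delta w=-h\,\mathbb P\big(U\cdot Dw+w\cdot DU+w\cdot Dw\big).
$$

Let $1/2\le s\le13/2$. The standard transport commutator and product estimates [2], in the variable $x/h$, bound the contribution of the two terms containing $U$ by $Ca\|w\|_{(s)}^2$. The fractional Leibniz rule and $H^1\subset L^6$ give $h\|w\otimes w\|_{(s)}\lesssim\|w\|_{L^3}\|w\|_{(s+1)}$. Together with (2.3),

$$
\frac d{dt}\|w\|_{(s)}^2+\big(2-C\|w\|_{L^3}\big)\|w\|_{(s+1)}^2\le Ca\,\|w\|_{(s)}^2 . \tag{7.3}
$$

Also $\|w\|_{L^3}\lesssim h^{-1/2}\|w\|_{(1/2)}$.

Take $s=1/2$. By (7.2) and a continuity argument, $\|w\|_{(1/2)}=o(h^{1/2})$ and $C\|w\|_{L^3}\le1$ for as long as the solution exists in $[0,\tau]$. Inequality (7.3) also bounds its $L^2H^{3/2}$ norm. Hence the solution exists beyond $\tau$.

Divide $[0,\tau]$ into six equal intervals. Apply (7.3) successively with $s=\frac12,\frac32,\dots,\frac{13}2$. In each interval, choose a time at which the square of the next norm is at most its average. Each step gains one derivative at the cost of a factor $C\tau^{-1/2}$. Therefore

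$$
\|w(\tau)\|_{(13/2)}\lesssim\tau^{-3}\|w_0\|_{(1/2)}=o(h^{1/14}).
$$

This proves (7.1) and completes the proof of the Theorem. ∎

## References

1. A. Babin, A. Mahalov, B. Nicolaenko, *Global regularity of 3D rotating Navier–Stokes equations for resonant domains*, Indiana Univ. Math. J. 48 (1999), 1133–1176.
2. H. Bahouri, J.-Y. Chemin, R. Danchin, *Fourier Analysis and Nonlinear Partial Differential Equations*, Springer, 2011.
3. N. Burq, P. Gérard, N. Tzvetkov, *Strichartz inequalities and the nonlinear Schrödinger equation on compact manifolds*, Amer. J. Math. 126 (2004), 569–605.
4. J.-Y. Chemin, B. Desjardins, I. Gallagher, E. Grenier, *Mathematical Geophysics*, Oxford University Press, 2006.
5. B. Cheng, Z. N. Sakellaris, *Near resonance approximation of rotating Navier–Stokes equations*, arXiv:2110.04927.
6. A.-L. Dalibard, L. Saint-Raymond, *Mathematical study of the β-plane model for rotating fluids in a thin layer*, J. Math. Pures Appl. 94 (2010), 131–169.
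7. I. Gallagher, L. Saint-Raymond, *Weak convergence results for inhomogeneous rotating fluid equations*, J. Anal. Math. 99 (2006), 1–34; arXiv:math/0302103.
8. T. Gallay, V. Roussier-Michon, *Global existence and long-time asymptotics for rotating fluids in a 3D layer*, arXiv:0901.1199.
9. L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.
10. T. Iwabuchi, R. Takada, *Global solutions for the Navier–Stokes equations in the rotational framework*, Math. Ann. 357 (2013), 727–741.
11. N. Kishimoto, T. Yoneda, *Global solvability of the rotating Navier–Stokes equations with fractional Laplacian in a periodic domain*, arXiv:1702.07443.
12. Y. Koh, S. Lee, R. Takada, *Strichartz estimates for the Euler equations in the rotational framework*, J. Differential Equations 256 (2014), 707–744.
13. J. Li, Y. Li, H.-Y. Sun, *Quantitative global regularity for Navier–Stokes equations with odd viscosity on the cubic three-torus*, arXiv:2611.12862.
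14. M. Majdoub, M. Paicu, *Uniform local existence for inhomogeneous rotating fluid equations*, arXiv:0806.4658.
15. M. Zworski, *Semiclassical Analysis*, American Mathematical Society, 2012.
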